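# Overlap subsampling: design-free standard errors in high-dimensional regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the number of covariates is proportional to the sample size, the bootstrap, the jackknife and ordinary subsampling give inconsistent standard errors for regression M-estimators. El Karoui and Purdom suggested that a universal repair may be difficult to find. We give one for smooth losses and i.i.d. observations. It compares the statistic on heavily overlapping subsamples drawn without replacement, and extrapolates to zero overlap by a linear program. For any symmetric statistic, we bound its error in terms of a fourth cumulant, without assuming asymptotic linearity. In robust regression it gives asymptotically exact confidence intervals for every limit $p/n\to\kappa<1$. The unknown design may be elliptical, log-concave or a mixture, and the errors may be heteroskedastic.

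## 1. The problem and previous results

Let $\hat\beta\in\mathbb R^p$ be a regression M-estimator based on $n$ i.i.d. observations, with $p\asymp n$. Can one resampling method estimate the variance of a contrast $v^\top\hat\beta$ consistently, without knowing the design law or the error law?

El Karoui and Purdom [1] showed that the pairs bootstrap, the residual bootstrap and the jackknife fail. Their corrections depend on the data-generating model, and they concluded that "it may be difficult to have universal, robust bootstrapping techniques". Lei, Bickel and El Karoui [2] also note the lack of a design-independent correction. Clarté et al. [3] find similar failures, including that of subsampling, in regularized generalized linear models.

The best positive results known to us are the following.

* **General losses, special designs.** Variance formulas and data-driven corrections are available for Gaussian designs [4, 5, 6]. There are universality results for designs with independent entries [7].
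* **Least squares.** Leave-out formulas allow general designs and heteroskedasticity, but use the linearity of the estimator in the response [8, 9]. Liang and Ma [10] prove variance consistency of a diffusion bootstrap for least squares. They assume a strongly log-concave design, Gaussian noise and an accurately learned score.
* **Normality with unknown variance.** Louart [11] proves a central limit theorem for quadratically regularized estimators with uniformly convex loss, when the observations satisfy a Poincaré inequality. The normalization is the unknown standard deviation.
* **General statistics.** The delete-$d$ jackknife is consistent for asymptotically linear statistics [12]. Small-subsample methods [13] need the same limit law at sample sizes $o(n)$, where an unpenalized $\hat\beta$ is not even defined. Unbiased variance estimation is available for statistics of at most half the data [14]. Fixed-order extrapolation [15] and iterated jackknives [16] address the bias of the jackknife.

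We start from the idea of Kojadinovic and Stemikovskaya [17]. A subsample drawn without replacement is a genuine sample, even when its size $m$ is proportional to $n$. Validity can therefore be read off from the joint Gaussian behaviour of a few replicates, once their overlap is corrected for. For their asymptotically linear copula processes, the variance correction is the finite population factor $(1-m/n)^{-1}$. In high dimensions the right correction depends on the unknown law. We show that it can be learned by varying the overlap.

## 2. Results

### 2.1 The estimator

Let $Z_1,Z_2,\dots$ be i.i.d. with law $P$, and suppose $Z_1,\dots,Z_n$ are observed. Everything may depend on $n$. Fix $1\le d\le n/2$, and put $m=n-d$ and $\varepsilon=d/n$.

Let $T$ be a symmetric function of $m$ observations. Write $T(S)$ for its value on $(Z_i)_{i\in S}$, and assume $\sigma^2=\operatorname{Var}T(S)\in(0,\infty)$.

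A *$t$-pair* $(S,S')$ is drawn independently of the data, as follows. Choose a uniform $m$-subset $S\subset[n]$ and an independent $J\sim\min\{\mathrm{Bin}(m,t),d\}$. Obtain $S'$ by exchanging $J$ uniformly chosen elements of $S$ for $J$ uniformly chosen elements of $[n]\setminus S$.

Given positive integers $K$ and $B$, the estimator is computed in three steps.

1. For $t_l=\varepsilon l/(2K)$, $l=1,\dots,K$, let $\hat D_l$ be the average of $\frac12(T(S)-T(S'))^2$ over $B$ independent $t_l$-pairs.
2. Let $\hat a\in[0,\infty)^m$ be any measurable minimizer of
$$\sum_{l=1}^K\Big|\hat D_l-\sum_{k=1}^m a_k\{1-(1-t_l)^k\}\Big|.$$
3. Return $\hat V=\sum_k\hat a_k$.

For centred $Y$, let $\kappa_4(Y)=EY^4-3(EY^2)^2$. When $ET^4<\infty$, define
$$\eta=\sigma^{-4}\max_{S_1,\dots,S_4}\big|\kappa_4\big(T(S_1)-T(S_2)+T(S_3)-T(S_4)\big)\big|.$$
The maximum is over $m$-subsets of $[n]$, not necessarily distinct.

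**Theorem 1.**

(a) There are absolute constants $c,C>0$ with the following property. If $N=\min\{K,-\log(\eta+1/d+1/B)\}$ satisfies $\varepsilon N\ge C$, then
$$\Pr\big(|\hat V/\sigma^2-1|>Ce^{-c\varepsilon N}\big)\le Ce^{-cN}.$$

(b) Let $n,K,B\to\infty$ with $\varepsilon$ bounded away from zero. Suppose that, for every sequence of quadruples of $m$-subsets, every weak limit point of $\big((T(S_a)-ET)/\sigma\big)_{a\le4}$ is a centred Gaussian vector with unit variances. Then $\hat V/\sigma^2\to1$ in probability. Fourth moments are not needed.

Some condition is necessary. If $Z_i\sim N(h/\sqrt n,1)$ and $T=m\bar Z_m^2$, then $\sigma^2=2+4h^2m/n$. By contiguity, no estimator is ratio-consistent for all $h$.

### 2.2 Regression

Let $Z=(x,y)$ with $x\in\mathbb R^p$. For a deterministic matrix $\Lambda\succeq0$ and an index set $A$, let $\beta_A$ minimize
$$F_A(b)=\frac1n\sum_{i\in A}\ell(y_i,x_i^\top b)+\frac12b^\top\Lambda b .$$
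Put $\hat\beta=\beta_{[n]}$, and fix a deterministic unit vector $v$.

Primes on $\ell$ denote derivatives in its second argument, and $\|\cdot\|_s$ is the $L^s$ norm. Constants do not depend on $n$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-r})$ for every $r$.

**(A1)** $p\le Cn$, and $\sup_{|u|=1}\|u^\top x\|_s\le C_s$ for every $s<\infty$.

**(A2)** The function $\ell(y,\cdot)$ is convex and $C^5$, with derivatives of orders 2 to 5 bounded by $C$. For some deterministic $\beta^\circ$, $\|\ell'(y,x^\top\beta^\circ)\|_s\le C_s$ for every $s<\infty$.

**(A3)** There are $R,c,\delta_0>0$ such that each $A$ with $(1-\delta_0)n\le|A|\le n$ is *regular* w.o.p., uniformly in $A$. Regular means that $\beta_A$ exists, that $|\beta_A-\beta^\circ|\le R$, and that $\nabla^2F_A(b)\succeq cI$ for $|b-\beta^\circ|\le R+1$.

Condition (A3) is verified in both corollaries below.

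For the analysis, reset $\beta_A=\beta^\circ$ when $A$ is not regular. W.o.p. this changes none of polynomially many fits. Let $\mu_n$ and $\sigma_n^2$ be the mean and variance of $v^\top\hat\beta$ after the reset. If the original estimator satisfies $E|\hat\beta-\beta^\circ|^4\le n^C$, these equal its mean and variance up to $O(n^{-r})$ for every $r$.

Compute $\hat V$ from $T(S)=v^\top\beta_S$, with
$$\varepsilon\to0,\qquad \varepsilon\log n\to\infty,\qquad \log n\le K\le n^C,\qquad n^c\le B\le n^C. \tag{1}$$
For example, take $d=\lfloor n/\sqrt{\log n}\rfloor$, $K=\lceil\log n\rceil$ and $B=n$.

**Theorem 2.** Assume (A1)–(A3), (1), and $\liminf n\sigma_n^2>0$. Then
$$\hat V/\sigma_n^2\to1\ \text{ in probability},\qquad (v^\top\hat\beta-\mu_n)\big/\sqrt{\hat V}\Rightarrow N(0,1).$$

**Corollary 3 (unpenalized robust regression).** Let $y=x^\top\beta^\circ+e$, $\Lambda=0$ and $\ell(y,t)=\rho(y-t)$. Here $\rho$ is a fixed $C^5$ function with $\rho(0)=\rho'(0)=0$, $\rho''>0$, and bounded derivatives of orders 2 to 5. Assume (A1), (1), $p/n\le\kappa<1$, and the following.

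1. For some $\gamma>\kappa$, $\Pr(|u^\top x|\le t)\le Ct^\gamma$ for all unit $u$ and all $t>0$.
2. Either $\|e\|_s\le C_s$ for all $s$, or $\rho'$ is bounded and the laws of $e$ are tight.
3. Given $x$, the error $e$ has an absolutely continuous density with Fisher information at most $C$.

Then the conclusions of Theorem 2 hold. Suppose also that $(x,e)\overset d=(-x,e)$, or that $\rho$ is even and $(x,e)\overset d=(x,-e)$. Then
$$\Pr\Big(|v^\top\hat\beta-v^\top\beta^\circ|\le z_{1-\alpha/2}\sqrt{\hat V}\Big)\to1-\alpha .$$

The admissible losses include the square, pseudo-Huber and $\log\cosh$ losses. The last two allow Cauchy errors.

The admissible designs include isotropic log-concave laws and mixtures of their bounded translates. They also include $x=\lambda g$, with $g\sim N(0,I)$ and an independent Gaussian, uniform or exponential multiplier $\lambda$. By equivariance, the design conditions need only hold after an unknown invertible linear change of coordinates.

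**Corollary 4 (ridge penalty, no model).** Assume (A1), (A2) with $\beta^\circ=0$, and $\Lambda\succeq cI$. Suppose $\ell\ge0$ and $\|\ell(y,0)\|_s\le C_s$ for all $s$. Then (A3) holds.

Thus Theorem 2 covers every nondegenerate contrast in ridge logistic regression, including $p>n$, with an arbitrary law of $y$ given $x$.

**What is new.** To our knowledge, Theorem 2 gives the first consistent standard errors for non-quadratic M-estimators with $p\asymp n$ under design assumptions that involve only one-dimensional marginals. A single procedure works in every case, and it uses only the values of the refitted statistic. The underlying central limit theorem requires no Poincaré inequality, no uniformly convex loss and no penalty.

**Scope.** We do not treat fixed designs or nonsmooth objectives, such as the $L_1$ loss, the exact Huber loss or the lasso. Without symmetry, the interval covers $\mu_n$, which need not equal $v^\top\beta^\circ$. Under (1) the guaranteed convergence is slow, and we make no claim about small samples.

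## 3. Proof of Theorem 1

Normalize so that $ET=0$ and $\sigma^2=1$.

### 3.1 The overlap curve

Let $a_k\ge0$ be the variance of the order-$k$ part of the Hoeffding decomposition of $T$ (see [18]). Then $\sum_ka_k=1$. By orthogonality, when $|S\setminus S'|=j$,
$$\Gamma(j):=\tfrac12E(T(S)-T(S'))^2=\sum_{k=1}^ma_k\Big\{1-\binom{m-j}k\Big/\binom mk\Big\}.$$
So $\Gamma$ is nondecreasing and concave, with $\Gamma(0)=0$ and $\Gamma(m)=1$. Averaging over $j\sim\mathrm{Bin}(m,t)$ gives
$$D(t)=\sum_ka_k\{1-(1-t)^k\}.$$
The variance is $D(1)$, whereas the jackknife measures $D'(0)=\sum_k ka_k$. The finite population correction treats $D$ as linear.

For $t\le\varepsilon/2$, Chebyshev's inequality gives $\Pr(\mathrm{Bin}(m,t)>d)\le2/d$. Hence
$$|E\hat D_l-D(t_l)|\le2/d. \tag{2}$$

### 3.2 Concentration

Take two independent $t$-pairs, and put $U_i=T(S_i)-T(S_i')$ for $i=1,2$. Let $\mathcal S$ denote the four subsets.

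Any member of the first pair and any member of the second are independent and uniform. The size $J'$ of their set difference is therefore hypergeometric, with mean $\nu=dm/n\ge d/2$ and variance at most $d/4$.

Extend $\Gamma$ by linear interpolation. Concavity gives $|\Gamma(J')-\Gamma(\nu)|\le|J'-\nu|/\nu$, whose $L^2$ norm is at most $d^{-1/2}$. Since $\operatorname{Cov}(U_1,U_2\mid\mathcal S)$ is a signed sum of four such terms,
$$E\big[\operatorname{Cov}(U_1,U_2\mid\mathcal S)^2\big]\le16/d. \tag{3}$$

For centred $U,W$ with finite fourth moments,
$$\operatorname{Cov}(U^2,W^2)=2\operatorname{Cov}(U,W)^2+\frac{\kappa_4(U+W)+\kappa_4(U-W)-2\kappa_4(U)-2\kappa_4(W)}{12}.$$
Apply this conditionally on $\mathcal S$. The variables $E[U_1^2\mid\mathcal S]$ and $E[U_2^2\mid\mathcal S]$ are independent, so
$$\operatorname{Cov}(U_1^2,U_2^2)\le32/d+\eta/2.$$
Also $EU_1^4\le12+\eta$. Put $\mathcal E=K^{-1}\sum_l|\hat D_l-D(t_l)|$. These bounds and (2) give
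$$E\mathcal E\le C(\eta+1/d+1/B)^{1/2}. \tag{4}$$

Under the hypotheses of (b), we instead show that $E\mathcal E\to0$. Since $T\Rightarrow N(0,1)$ and $ET^2=1$, the variables $T^2$ are uniformly integrable. So are the $U_i^2$, uniformly in $t$.

Fix $M$. Along any deterministic sequence of quadruples with $\operatorname{Cov}(U_1,U_2)\to0$, every limit point of $(U_1,U_2)$ is Gaussian with independent coordinates. Along such a sequence, therefore,
$$\operatorname{Cov}(U_1^2\wedge M,U_2^2\wedge M)\to0.$$
By (3), the same holds for the random pairs, uniformly in $t$. Thus the truncated version of $\hat D_l$ has variance tending to zero, uniformly in $l$. Letting $M\to\infty$ and using (2) gives $E\mathcal E\to0$.

### 3.3 Extrapolation

The next lemma is a discrete form of the classical two-constants theorem. Its constants do not depend on $m$.

**Lemma 5.** Let $f(z)=\sum_{k=1}^mb_k(1-z^k)$. For every integer $1\le r\le K/4$,
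$$|f(0)|\le2e^{-\varepsilon r/4}\sum_k|b_k|+\frac{500^r}K\sum_{l=1}^K|f(1-t_l)|.$$

*Proof.* Put $\tau=\varepsilon/2$ and $s=\tau/(4r)$. Each of the intervals
$$\big(\tau/2+(2j-1)s,\ \tau/2+2js\big],\qquad j=1,\dots,r,$$
contains at least $K/(8r)$ grid points. In the $j$th interval choose a grid point $t$ minimizing $|f(1-t)|$, and put $z_j=1-t$. Then
$$\sum_j|f(z_j)|\le\frac{8r}K\sum_l|f(1-t_l)|.$$

Let $\Pi(z)=\prod_j(z-z_j)/(1-z_jz)$. It has modulus one on the unit circle, and $|\Pi(0)|\le e^{-\tau r/2}$. Since $|z_i-z_j|\ge|i-j|s$ and $1-z_iz_j\le2\tau$,
$$|\Pi'(z_j)|\ge\frac{(j-1)!\,(r-j)!}{(8r)^{r-1}}\ge(16e)^{-r}.$$
The residue theorem gives
$$\frac1{2\pi i}\oint_{|z|=1}\frac{f(z)}{z\Pi(z)}\,dz=\frac{f(0)}{\Pi(0)}+\sum_j\frac{f(z_j)}{z_j\Pi'(z_j)}.$$
The left side has modulus at most $2\sum_k|b_k|$. To finish, use $z_j\ge3/4$ and $\frac43\cdot8r(16e)^r\le500^r$. ∎

Apply the lemma with $b=\hat a-a$. The true vector $a$ is feasible in step 2, so $K^{-1}\sum_l|f(1-t_l)|\le2\mathcal E$. Nonnegativity gives
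$$\sum_k|b_k|\le\hat V+1\le|\hat V-1|+2.$$
Whenever $e^{-\varepsilon r/4}\le1/4$, rearranging yields
$$|\hat V-1|\le8e^{-\varepsilon r/4}+4\cdot500^r\,\mathcal E. \tag{5}$$

For (a), take $r=\lfloor N/50\rfloor$, so that $500^r\le e^{N/8}$. By (4) and Markov's inequality, $\mathcal E\le e^{-N/4}$ with probability at least $1-Ce^{-N/4}$. Now use (5).

For (b), let $n\to\infty$ in (5) with $r$ fixed, and then let $r\to\infty$. ∎

## 4. Facts about the design

Write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le n^\delta Y$ w.o.p. for every $\delta>0$. All such bounds below are uniform in indices and in deterministic vectors. They therefore survive maxima over $O(n)$ indices.

After the reset, the variables whose moments we take have all moments bounded polynomially in $n$. For them, $X\prec n^{-a}$ implies $\|X\|_s\le n^{-a+o(1)}$ for each $s$. It also implies that conditional expectations of $X$ are $O_\prec(n^{-a})$.

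By Rosenthal's inequality, an average of $n$ i.i.d. variables with bounded moments of all orders is within any fixed distance of its mean w.o.p.

Under (A1), $\big\||x|\big\|_s\le C_s\sqrt p$, and $a^\top x\prec|a|$ whenever $a$ is independent of $x$. The matrix Chernoff inequality [19], applied after truncation at $|x_k|^2\le n^{1+\delta}$, gives $\|\sum_{k\le n}x_kx_k^\top\|_{\rm op}\prec n$. Hence, for arbitrary and possibly data-dependent $a$ and $(c_k)$,
$$\sum_k(x_k^\top a)^2\prec n|a|^2,\qquad\Big|\sum_kc_kx_k\Big|^2\prec n\sum_kc_k^2,\qquad\Big\|\sum_kc_kx_kx_k^\top\Big\|_{\rm op}\prec n\max_k|c_k|. \tag{6}$$

The next proof uses random rounding, as in Livshyts [20].

**Lemma 6.** Assume (A1).

(i) For every $\delta>0$ there is $M$ such that, w.o.p., every unit $u$ has $|x_i^\top u|>M$ for at most $\delta n$ indices $i\le n$.

(ii) Suppose $p\le\kappa n$ and condition 1 of Corollary 3 holds. Then there are $\delta,t_0>0$ such that, w.o.p., every unit $u$ has $|x_i^\top u|>t_0$ for at least $3\delta n$ indices $i\le n$.

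*Proof.* For $t\le1/2$, let $\mathcal N_t=\{w\in(t/\sqrt p)\mathbb Z^p:1/2\le|w|\le2\}$. Comparing volumes gives $|\mathcal N_t|\le(C/t)^p$.

W.o.p., $\sum_i|x_i|^2\le Cnp$. Work on this event. Given a unit vector $u$, round its coordinates independently and without bias to neighbouring lattice values. The resulting vector $w$ lies in $\mathcal N_t$, and the mean of $\sum_i(x_i^\top(u-w))^2$ over the rounding is at most $Ct^2n$. So some $w\in\mathcal N_t$ satisfies
$$|x_i^\top(u-w)|\le Ct/\sqrt\delta\quad\text{for all but }\delta n\text{ indices}. \tag{7}$$

For (i), take $t=1/2$. The probability that some $w\in\mathcal N_t$ has $|x_i^\top w|>M$ for at least $\delta n$ indices is at most $C^n(C/M^2)^{\delta n}$. This is below $e^{-n}$ for large $M$. Use (7), enlarge $M$, and rename $2\delta$ as $\delta$.

For (ii), choose $\delta$ with $\gamma(1-4\delta)>\kappa$. Suppose the claim fails with $t_0=t$. By (7), some $w\in\mathcal N_t$ then has $|x_i^\top w|\le C_\delta t$ for at least $(1-4\delta)n$ indices. For small $t$, this event has probability at most
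$$(C/t)^{\kappa n}\,2^n\,(C_\delta't^\gamma)^{(1-4\delta)n}\le e^{-n}.\qquad\blacksquare$$

## 5. Proof of Theorem 2

We show that subsample statistics are jointly close to Gaussian, and that deleting $o(n)$ observations does not change the variance to first order.

The leave-one-out approximation below goes back to El Karoui et al. [21]. Louart [11], building on Chatterjee [22], also combines a second-order expansion with concentration of conditional covariances. Here we handle several overlapping samples at once. We also keep the leverage as a random function of the new observation, because under (A1) it need not concentrate.

All index sets in this section have size at most $n$ and equal to $n(1-o(1))$.

### 5.1 Adding one observation

For a regular set $A$, put $H=H_A=\nabla^2F_A(\beta_A)$ and $G=G_A=H^{-1}$. For a nonregular set, put $G=0$. For $k\in A$, write $\ell_k^{(r)}=\ell^{(r)}(y_k,x_k^\top\beta_A)$.

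For $h\ge0$, let $\Psi=\Psi(y,t,h)$ be the unique solution of $\Psi=\ell'(y,t-h\Psi)$. Convexity gives $|\Psi|\le|\ell'(y,t)|$. With $\ell''$ and $\ell'''$ evaluated at $(y,t-h\Psi)$, implicit differentiation gives
$$\partial_t\Psi=\frac{\ell''}{1+h\ell''},\qquad\partial_t^2\Psi=\frac{\ell'''}{(1+h\ell'')^3},\qquad\partial_h\Psi=-\Psi\,\partial_t\Psi. \tag{8}$$

Let $z=(x,y)$ be an observation independent of $Z_A=(Z_k)_{k\in A}$. Define
$$g_k=\frac{x_k^\top Gx}n,\qquad h=\frac{x^\top Gx}n,\qquad\psi=\Psi(y,x^\top\beta_A,h),\qquad q(b)=\sum_{k\in A}\ell_k'''\,(x_k^\top Gb)\,g_k^2 .$$
A superscript $+$ refers to the sample with $z$ added. Put $\Delta=\beta^+-\beta_A$, and
$$\phi_A(z)=n\,v^\top\Delta,\qquad\tilde\phi_A(z)=-\psi\,x^\top Gv-\tfrac12\psi^2q(v).$$

**Lemma 7.** In (a) and (c), $b$ is a deterministic unit vector.

(a) The variables $\psi$, $\sqrt n\,g_k$, $q(b)$ and $\tilde\phi_A(z)$ have $L^s$ norms at most $C_s$.

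(b) $\Delta=-\psi Gx/n+r$ with $|r|\prec1/n$, and $\phi_A(z)-\tilde\phi_A(z)\prec n^{-1/2}$.

(c) $\|x_k^\top G_Ab\|_s\le C_s$ for $k\in A$.

(d) Let $a,b$ be random vectors such that $(a,b,Z_A)$ is independent of $z$, and $b$ is independent of $Z_A$. Then
$$a^\top\Delta\prec|a|/n,\qquad a^\top(G^+-G)b\prec|a||b|/n.$$

*Proof.* (a) We have $|\psi|\le|\ell'(y,x^\top\beta^\circ)|+C|x^\top(\beta_A-\beta^\circ)|$. Conditioning on $Z_A$ gives the bounds for $\psi$ and $g_k$.

A nonnegative function $f$ on $\mathbb R$ with $|f''|\le C$ satisfies $(f')^2\le2Cf$. Taking $f=\ell''(y_k,\cdot)$ gives
$$\sum_k(\ell_k''')^2(x_k^\top Gb)^2\le Cn\,b^\top Gb\le Cn.$$
By Cauchy–Schwarz, $q(b)^2\le Cn^{-1}\sum_k(\sqrt n\,g_k)^4$. The remaining bounds follow.

(b) Put $\tilde\beta=\beta_A-\psi Gx/n$, so that $\ell'(y,x^\top\tilde\beta)=\psi$. Expand $\nabla F_A$ at $\beta_A$. The linear term is $-\psi x/n$, which cancels the contribution of $z$ to the gradient. By (6) and $g_k\prec n^{-1/2}$,
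$$\xi:=\nabla F^+(\tilde\beta)=\frac{\psi^2}{2n}\sum_k\ell_k'''g_k^2x_k+O_\prec(n^{-3/2}),\qquad|\xi|\prec1/n.$$

Let $\bar H$ be the average Hessian of $F^+$ on the segment from $\tilde\beta$ to $\beta^+$. W.o.p., $\bar H\succeq cI$, and so $r=-\bar H^{-1}\xi\prec1/n$.

On this segment each predictor with $k\in A$ differs from $x_k^\top\beta_A$ by $O_\prec(n^{-1/2})$. Thus $\bar H-H$ is the sum of a matrix of norm $O_\prec(n^{-1/2})$ and a bounded multiple of $xx^\top/n$. Since $x^\top Gv\prec1$,
$$\bar H^{-1}v-Gv=-\bar H^{-1}(\bar H-H)Gv\prec n^{-1/2}.$$
Therefore $n\,v^\top r=-\frac12\psi^2q(v)+O_\prec(n^{-1/2})$, which proves (b).

(c) Write $H^+=H+Q+wxx^\top/n$, where $0\le w\le C$ and
$$Q=\frac1n\sum_{k\in A}\omega_kx_kx_k^\top,\qquad\omega_k=\ell''(y_k,x_k^\top\beta^+)-\ell_k''=\ell_k'''\,x_k^\top\Delta+O_\prec(1/n). \tag{9}$$
By (b) and (6),
$$\|Q\|_{\rm op}\prec n^{-1/2},\qquad \sum_k(\omega_k+\psi\ell_k'''g_k)^2\prec1/n.$$
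The resolvent expansion and Cauchy–Schwarz then give
$$\begin{aligned}x^\top(H+Q)^{-1}b&=x^\top Gb-\sum_k\omega_kg_k\,x_k^\top Gb+O_\prec(n^{-1/2})\\&=x^\top Gb+\psi q(b)+O_\prec(n^{-1/2}).\end{aligned}$$
The Sherman–Morrison formula gives $|x^\top G^+b|\le|x^\top(H+Q)^{-1}b|$ w.o.p. Hence $\|x^\top G^+b\|_s\le C_s$ by (a). Apply this to the set $A\setminus\{k\}$ with $z=Z_k$.

(d) The first bound follows from (b). For the second, put $W=H^+-H$ and use
$$G^+-G=-GWG+GWG^+WG.$$
We have $|WGa|\prec|a|n^{-1/2}$, and likewise for $b$. So the second term contributes $O_\prec(|a||b|/n)$. So do the rank-one part of $W$ and the remainder in (9).

What remains is $-\chi^\top\Delta$, where
$$\chi=\frac1n\sum_k\ell_k'''\,(x_k^\top Ga)(x_k^\top Gb)\,x_k.$$
By (c), applied conditionally on $b$, we have $\max_k|x_k^\top Gb|\prec|b|$. Then (6) gives $|\chi|\prec|a||b|$. Since $\chi$ is a function of $(a,b,Z_A)$, the first bound of (d) applies to it. ∎

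### 5.2 Covariances of influence functions concentrate

Write $Pf$ and $\operatorname{Cov}_P$ for integration over $z\sim P$ with the data held fixed. By (A1), $|P[fx]|\le C(Pf^2)^{1/2}$.

**Lemma 8.** For index sets $A,A'$ of size less than $n$, with any overlap,
$$\operatorname{Var}\big(\operatorname{Cov}_P(\phi_A,\phi_{A'})\big)\le n^{-1+o(1)}.$$

*Proof.* By Lemma 7(a,b), it suffices to treat $Y=\operatorname{Cov}_P(\tilde\phi_A,\tilde\phi_{A'})$. We use the Efron–Stein inequality [18] in the form
$$\operatorname{Var}Y\le\sum_jE(Y-Y_j)^2,$$
where $Y_j$ is any variable not depending on $Z_j$. Take $Y_j$ to be $Y$ with $j$ removed from both sets. It suffices to prove $Y-Y_j\prec1/n$.

Consider, then, adding $Z_j$ to a set $A$ that does not contain $j$. The test point $z=(x,y)$ is independent of all the data. In this proof, $\Delta$, $G^+$ and increments $\delta(\cdot)$ refer to the addition of $Z_j$.

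Put $\theta=x^\top Gv$ and $\theta_k=x_k^\top Gv$. Both are $O_\prec(1)$, the second by Lemma 7(c). Lemma 7(d) gives
$$x^\top\Delta,\ x_k^\top\Delta,\ \delta\theta,\ \delta\theta_k\prec n^{-1/2},\qquad\delta h,\ \delta g_k\prec1/n.$$
By (8) and Taylor's formula,
$$\delta\psi=(\partial_t\Psi)\,x^\top\Delta+O_\prec(1/n),\qquad\delta\ell_k'''=\ell_k^{(4)}x_k^\top\Delta+O_\prec(1/n).$$

Now expand the increment of $q=q(v)=\sum_k\ell_k'''\theta_kg_k^2$. The new summand is $O_\prec(1/n)$. The terms containing at least two increments also sum to $O_\prec(1/n)$. Therefore
$$\delta q=\chi_1^\top\Delta+\chi_2^\top(G^+-G)v+n^{-1}\chi_3^\top(G^+-G)x+O_\prec(1/n),$$
where
$$\chi_1=\sum_k\ell_k^{(4)}\theta_kg_k^2x_k,\qquad\chi_2=\sum_k\ell_k'''g_k^2x_k,\qquad\chi_3=2\sum_k\ell_k'''\theta_kg_kx_k.$$
These vectors do not depend on $Z_j$. By (6), $|\chi_1|,|\chi_2|\prec1$ and $|\chi_3|\prec\sqrt n$. Lemma 7(d) now gives $\delta q\prec1/n$. Consequently,
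$$\delta\tilde\phi_A(z)=-\psi\,x^\top(G^+-G)v-(\theta+\psi q)(\partial_t\Psi)\,x^\top\Delta+O_\prec(1/n). \tag{10}$$
In particular, $\delta\tilde\phi_A(z)\prec n^{-1/2}$.

Let $f$ be a random function that does not depend on $Z_j$ and satisfies $\|f(z)\|_s\le C_s$ for all $s$. Integrating (10) against $f$ gives
$$P[f\,\delta\tilde\phi_A]=-P[f\psi x]^\top(G^+-G)v-P[f(\theta+\psi q)(\partial_t\Psi)x]^\top\Delta+O_\prec(1/n).$$
The two integrated vectors do not depend on $Z_j$, and their norms are $O_\prec(1)$. So $P[f\,\delta\tilde\phi_A]\prec1/n$ by Lemma 7(d).

Finally, with $A,A'$ denoting the sets after removal of $j$,
$$Y-Y_j=\operatorname{Cov}_P(\delta\tilde\phi_A,\tilde\phi_{A'})+\operatorname{Cov}_P(\tilde\phi_A,\delta\tilde\phi_{A'})+\operatorname{Cov}_P(\delta\tilde\phi_A,\delta\tilde\phi_{A'}).$$
An increment is zero if the original set did not contain $j$. Each of the three terms is $O_\prec(1/n)$. ∎

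### 5.3 Joint Gaussian approximation

**Lemma 9.** Let $S_1,\dots,S_4\subset[n]$ have size $m$ or $n$, and let $|\lambda_a|\le1$. Put
$$X=\sqrt n\sum_a\lambda_av^\top(\beta_{S_a}-E\beta_{S_a}).$$
Let $X^*$ be centred Gaussian with the same variance. Then $\operatorname{Var}X\le C$. Moreover, if $f$ is $C^3$ and $|f''(t)|+|f'''(t)|\le C(1+t^2)$, then
$$|Ef(X)-Ef(X^*)|\le n^{-1/2+o(1)},$$
uniformly in the sets and coefficients.

*Proof.* Let $\mathcal F_i=\sigma(Z_1,\dots,Z_i)$. The martingale differences of $X$ are
$$M_i=n^{-1/2}\sum_{a:\,i\in S_a}\lambda_a\{\gamma_{a,i}(Z_i)-P\gamma_{a,i}\},\qquad\gamma_{a,i}(z)=E[\phi_{S_a\setminus\{i\}}(z)\mid\mathcal F_{i-1}].$$
Lemma 7 gives $\|M_i\|_s\le C_sn^{-1/2}$. In particular, $\operatorname{Var}X\le C$.

Take $A=S_a\setminus\{i\}$. Obtain $A'$ from $S_b\setminus\{i\}$ by replacing its indices larger than $i$ with new indices larger than $n$. Given $\mathcal F_{i-1}$, the functions $\phi_A$ and $\phi_{A'}$ are independent. Hence
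$$\operatorname{Cov}_P(\gamma_{a,i},\gamma_{b,i})=E[\operatorname{Cov}_P(\phi_A,\phi_{A'})\mid\mathcal F_{i-1}].$$
By Lemma 8, the conditional variance $V_i=E[M_i^2\mid\mathcal F_{i-1}]$ satisfies $\|V_i-EV_i\|_2\le n^{-3/2+o(1)}$.

Take $M_i^*\sim N(0,EV_i)$, independent of each other and of the data. Put $W_i=\sum_{j<i}M_j+\sum_{j>i}M_j^*$. Burkholder's inequality gives $\|W_i\|_s\le C_s$. By Taylor's formula,
$$Ef(W_i+M_i)-Ef(W_i+M_i^*)=\tfrac12E[f''(W_i)(V_i-EV_i)]+O(n^{-3/2}).$$
The right side has modulus at most $n^{-3/2+o(1)}$. Summing over $i$ proves the lemma. ∎

### 5.4 Returning to the full sample

**Lemma 10.** If $d/n\to0$, then $n\operatorname{Var}\big(v^\top(\beta_{[n]}-\beta_{[m]})\big)\to0$.

*Proof.* Let $A=[n-1]$ and $A'=[m-1]$, and let $z$ be an independent observation. By Efron–Stein and Lemma 7, the quantity in question is at most
$$Cd/n+E(\phi_A(z)-\phi_{A'}(z))^2.$$
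By Lemma 7(a,b), it suffices to prove $\tilde\phi_A(z)-\tilde\phi_{A'}(z)\to0$. Limits below are in probability, and we work on the event that both sets are regular.

We use the following fact.

> $(*)$ Let the random vector $\zeta$ be invariant under permutations of the observations in $A'$. If $\zeta\to0$, then $x_1^\top\zeta\to0$.

Indeed, by exchangeability, $\Pr(|x_1^\top\zeta|>M|\zeta|)$ is the expected fraction of $k\in A'$ with $|x_k^\top\zeta|>M|\zeta|$. By Lemma 6(i), its upper limit is arbitrarily small for large $M$.

*The minimizers.* We have
$$\nabla F_A(\beta_{A'})=\frac1n\sum_{k\in A\setminus A'}\ell'(y_k,x_k^\top\beta_{A'})x_k.$$
Given $Z_{A'}$, the $d$ summands are i.i.d. Their mean has norm at most $C$, and their mean squared norm is at most $Cn$. The gradient therefore has mean squared norm at most $Cd/n$. Strong convexity gives $\beta_A-\beta_{A'}\to0$, and $(*)$ gives $x_1^\top(\beta_A-\beta_{A'})\to0$.

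*The inverse Hessians.* Let $w_k$ and $w_k'$ be the weights $\ell_k''$ for $A$ and $A'$, with $w_k'=0$ for $k\notin A'$. For a deterministic unit vector $b$, put
$$\zeta=(G_A-G_{A'})b,\qquad u=(G_A+G_{A'})b.$$
Then $(H_A+H_{A'})\zeta=-(H_A-H_{A'})u$. Multiply by $\zeta^\top$, and use Cauchy–Schwarz with $|w_k-w_k'|\le w_k+w_k'$. This gives
$$2c|\zeta|^2\le\zeta^\top(H_A+H_{A'})\zeta\le\frac1n\sum_{k\in A}|w_k-w_k'|\,(x_k^\top u)^2.$$
Each $x_k^\top u$ has bounded fourth moment, by Lemma 7(c) and, for $k\notin A'$, independence. The right side therefore has mean at most $C\|w_1-w_1'\|_2+Cd/n$, which tends to zero.

This bound is uniform in $b$. Taking $b=v$, and then $b=x/|x|$ conditionally on $x$, we obtain
$$(G_A-G_{A'})v\to0,\qquad(G_A-G_{A'})x/\sqrt n\to0. \tag{11}$$

*The influence functions.* The values of $x^\top\beta$, $x^\top Gv$ and $h$ for the two sets now differ by $o_P(1)$. By (8), so do the values of $\psi$. Finally, write
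$$q(v)=\frac1n\sum_k\ell_k'''\,(x_k^\top Gv)\,(x_k^\top Gx/\sqrt n)^2.$$
Every factor has bounded moments of all orders. For $k\in A'$, each factor changes by $o_P(1)$, by (11), $(*)$ and exchangeability. The remaining indices contribute $O(d/n)$ in $L^1$. So $q(v)$ also changes by $o_P(1)$. ∎

### 5.5 Conclusion

Apply Lemma 9 to the single set $[n]$, with sines and cosines as test functions. Since $n\sigma_n^2$ is bounded above and below, this gives
$$(v^\top\hat\beta-\mu_n)/\sigma_n\Rightarrow N(0,1).$$

Lemma 10 shows that the subsample variance $\sigma^2=\operatorname{Var}(v^\top\beta_{[m]})$ satisfies $\sigma^2/\sigma_n^2\to1$. Lemma 9 with $f(t)=t^4$ then gives $\eta\le n^{-1/2+o(1)}$.

By (1), the number $N$ in Theorem 1(a) is at least $c\log n$, so $\varepsilon N\to\infty$. Hence $\hat V/\sigma^2\to1$ in probability. Slutsky's lemma completes the proof of Theorem 2. ∎

## 6. Proofs of the corollaries

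**Corollary 4.** The Hessian is at least $cI$ everywhere. Also, w.o.p.,
$$\tfrac c2|\beta_A|^2\le F_A(\beta_A)\le F_A(0)\le C.\qquad\blacksquare$$

**Corollary 3.** Condition (A2) is immediate. We check (A3), the variance lower bound and the centring.

*Location of the minimizer.* Take $\delta,t_0$ from Lemma 6(ii), and let $A\subset[n]$ have $|A|\ge(1-\delta)n$. Choose $M$ so that $\pi=\sup_n\Pr(|e|>M)\le\delta/2$. W.o.p., every unit $u$ has at least $\delta n$ indices $i\in A$ with both $|x_i^\top u|>t_0$ and $|e_i|\le M$.

We have $\rho\ge0$, and $\rho(t)\ge c_1|t|-C$ for some $c_1>0$. So the terms with $|e_i|\le M$ contribute at least $c_1\delta t_0R-C_M$ to
$$F_A(\beta^\circ+Ru)-F_A(\beta^\circ). \tag{12}$$

If the errors have bounded moments, the other terms contribute at least $-n^{-1}\sum_i\rho(e_i)\ge-C$, w.o.p.

If instead $\rho'$ is bounded, they contribute at least $-CRW/n$ w.o.p., where
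$$W=\sup_{|u|\le1}\sum_{i\le n}|x_i^\top u|\,\mathbf 1\{|e_i|>M,\ |x_i|\le n^{3/4}\}.$$
Symmetrization and contraction give $EW\le Cn\pi^{1/4}$. The variable $Y=W/n^{3/4}$ is a supremum of sums of independent $[0,1]$-valued terms, so it is self-bounding. By [23, Theorem 6.12],
$$\Pr(Y\ge EY+t)\le\exp\{-t^2/(2EY+2t/3)\}.$$
Thus, for large enough $M$, we have $CW/n\le c_1\delta t_0/2$ w.o.p.

In both cases, for a large constant $R$, (12) is positive for all unit $u$, w.o.p. By convexity, a minimizer then exists within distance $R$ of $\beta^\circ$.

*Curvature.* By tightness and Lemma 6(i), there is $M'$ with the following property w.o.p. For every $b$ with $|b-\beta^\circ|\le R+1$, all but $\delta n$ residuals satisfy $|y_i-x_i^\top b|\le M'$. Lemma 6(ii) then gives, for every unit $u$,
$$u^\top\nabla^2F_A(b)u\ge\delta t_0^2\min_{|t|\le M'}\rho''(t)>0.$$
This proves (A3).

*Variance lower bound.* Replace each $y_i$ by $y_i+s\,x_i^\top v$. W.o.p., this increases the original estimate $v^\top\hat\beta$ by exactly $s$.

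By condition 3, the shift moves the law of one observation by at most $Cs^2$ in squared Hellinger distance. For $s=c/\sqrt n$ with $c$ small, the two laws of the sample are therefore within total variation distance $1/2$.

If $\sigma_n/s\to0$ along a subsequence, the test $v^\top\hat\beta>\mu_n+s/2$ would distinguish these laws with error tending to zero. This is a contradiction, so $\liminf n\sigma_n^2>0$.

*Centring.* Either symmetry preserves the law of the sample and preserves regularity, while changing the sign of $\hat\beta-\beta^\circ$. Hence $\mu_n=v^\top\beta^\circ$, and Theorem 2 gives the stated coverage. ∎
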